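\documentclass{amsart}
\usepackage{amssymb,amsmath,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\cn}[1]{|#1|_{\mathrm{c}}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title[Sampling the fractional Brownian rough path]{Sampling the iterated
integrals of fractional Brownian motion at almost linear cost}
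\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{60G22, 60H35, 60L10, 60L20, 65C30}
\keywords{fractional Brownian motion, iterated integrals, rough paths,
Runge-Kutta methods, total variation}

\begin{abstract}
High order schemes for equations driven by a fractional Brownian motion
require its iterated integrals, for which no efficient sampling method has
been available. We give such a method for every Hurst index
$H\in(\frac14,1)$, every dimension and every truncation level. For any
$\delta>0$, it generates the iterated integrals over $n$ consecutive intervals
jointly, up to an error $\varepsilon$ in total variation, with
$\mathcal O(n(n/\varepsilon)^\delta)$ operations including all precomputation.
The method matches moments of the iterated integrals on short intervals, and a
smoothing property of the signature turns this into equality with high
probability on longer ones. As a consequence, we obtain derivative-free
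Runge-Kutta schemes of arbitrarily high order in the Wasserstein sense, without
any nondegeneracy assumption on the vector fields. Schemes built from the
increments of the driver reach the rate $2H-\frac12$.
\end{abstract}

\maketitle

\section*{Introduction}

Differential equations driven by a fractional Brownian motion are a standard
model for random dynamics with memory. Let $B$ be a $d$-dimensional fractional
Brownian motion with Hurst index $H\in(\frac14,1)$, and let $\X$ be the natural
rough path above $X(t)=(t,B(t))$. We are concerned with the simulation of
\begin{align}\label{eq:RDE}
 dy(t)=f(y(t))\,d\X(t),\qquad y(0)=y_0\in\R^m,\qquad t\in[0,1],
\end{align}
where $f=(f_0,\dots,f_d)$ are vector fields on $\R^m$.

Rough paths theory provides schemes of every order for \eqref{eq:RDE}, see
\cite{FV10}. Their input consists of the iterated integrals of $X$ over the
intervals of a grid. These have no tractable law, and for $H\ne\frac12$ those
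belonging to different intervals are dependent. The usual remedy, due to Deya,
Neuenkirch and Tindel \cite{DNT12}, is to use products of increments instead.
Redmann and Riedel \cite{RR20} carried it over to Runge-Kutta methods. By
comparing the $B$-series of the method with that of the solution, they showed
that a simplified method of order $p$ has the rate $\min\{(p+1)\alpha-1,r_0\}$.
Here $\alpha<H$ is the H\"older exponent and $r_0$ is the Wong-Zakai rate, which
for $H\le\frac12$ is arbitrarily close to $2H-\frac12$ \cite{FR14}. Raising $p$
therefore does not help, and the rate tends to zero as $H\downarrow\frac14$. The
same rate appears in the recent extension \cite{AFG26}. The obstruction is
visible already for the L\'evy area \cite{CC80,NTU10,NS16}. To get past it, one
has to generate the iterated integrals themselves. \smallskip

We show that this can be done at almost no extra cost. As in
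\cite{RR20}, a step of the equation sees the driver only
through finitely many coefficients of a series, so the driver can be exchanged
for any polygon with the same coefficients. We match these coefficients \emph{in
law}. On very short intervals, we exchange the fine structure of $B$ for one of
a few precomputed polygons, chosen at random so that many moments of the
coefficients are preserved. On somewhat longer intervals, the coefficients then
have almost exactly the right distribution. Our main result is Theorem
\ref{thm:main}, which reads as follows.

\begin{theorem*}
Fix $H\in(\frac14,1)$, a dimension $d$, a level $N$ and $\delta>0$. There is an
algorithm which, given $n$ and $\varepsilon$, performs at most
$Cn(n/\varepsilon)^\delta$ operations and whose output is within total variation
distance $\varepsilon$ of the joint law of all iterated integrals of $X$ of
order at most $N$ over the intervals $[\frac{k-1}n,\frac kn]$, $k=1,\dots,n$.
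\end{theorem*}

Writing down the output already takes $n$ operations. Feeding it into a
Runge-Kutta method removes $r_0$ from the rate (Theorem \ref{thm:global}).

\begin{corollary*}
Let $f$ be smooth and bounded with bounded derivatives. For every $p\ge3$,
$\alpha\in(\frac14,H)$, $q\ge1$ and $\delta>0$, there is a derivative-free scheme
with $n$ steps and total cost $\mathcal O(n^{1+\delta})$ which can be coupled
with the solution of \eqref{eq:RDE} so that the maximal error on the grid is
$\mathcal O(n^{1-(p+1)\alpha})$ in $L^q$.
\end{corollary*}

Thus every polynomial rate is attained, in terms of the total cost and for every
$H>\frac14$. As the output is not a function of prescribed increments of $B$,
this is consistent with the lower bounds in \cite{CC80,NS16}. \smallskip

Earlier work on this problem mostly concerns $H=\frac12$. The L\'evy area can be
sampled exactly in dimension two \cite{GL94} and approximately in any dimension
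\cite{Wik01}. The idea of passing the order barrier by means of a coupling is
due to Davie \cite{Dav14,Dav}, who reaches high orders under nondegeneracy
assumptions. Flint and Lyons \cite{FL15} obtain an order close to one without
such assumptions. These arguments rest on the independence of Brownian
increments. For $H\neq\frac12$ and general vector fields, we know of no earlier
scheme that can be simulated and has a rate above $2H-\frac12$, even if couplings
are allowed. The cubature formulas of \cite{Pas20} concern $H>\frac12$ and short
time horizons.

Several of our tools are borrowed. Replacing a driver by finitely many paths with
the same moments goes back to Kusuoka \cite{Kus01} and Lyons and Victoir
\cite{LV04}. Keeping their number small by recombination is due to Litterer and
Lyons \cite{LL12}. Approximations of $B$ by Ornstein-Uhlenbeck processes
originate in \cite{CC98}, and their fast convergence is studied in \cite{BB23}.
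Bally and Rey \cite{BR16} combine high weak order with the splitting technique
of \cite{Num78} to bound total variation errors for nondegenerate Markov
processes. For $H=\frac12$, our theorem is close in spirit to
\cite{Kus01,BR16}. The fractional case needs two further steps. The first is a
recombination across dyadic scales, which compresses a very fine Wong-Zakai
approximation at polylogarithmic cost. The second is a smoothing estimate which
holds uniformly in the background path, and so survives both conditioning and
the exchange of polygons. \smallskip

Section \ref{sec:loops} contains the smoothing estimate. Section
\ref{sec:markov} introduces the Markovian approximation of $B$, and Section
\ref{sec:algorithm} the algorithm. Its error is bounded in Section \ref{sec:tv}.
The consequences for \eqref{eq:RDE} are drawn in Section \ref{sec:global}.

\section*{Notation and basic definitions}

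\subsection*{General notation}
We write $|\cdot|$ for Euclidean norms and $\cn T$ for the Euclidean norm of the
coefficients of a polynomial map $T$. For random variables $U$ and $V$, we set
$\dtv(U,V)=\sup_A|\PP(U\in A)-\PP(V\in A)|$. Constants $c,c',c_0,c_1$ depend only
on $d$ and $N$. Constants $C$ may also depend on $H$, $\delta$ and the order of
the moments under consideration, but never on $n$ or $\varepsilon$. The values of
$c$ and $C$ may change from line to line.

An \emph{operation} is an arithmetic operation or comparison of real numbers, an
evaluation of $\exp$ or $\log$, or the generation of a uniform or standard normal
variable. An algorithm may store finitely many constants depending on $H,d,N$ and
$\delta$. Everything that depends on $n$ or $\varepsilon$ has to be computed and
is counted.

\subsection*{Signatures}
Fix $N\ge2$ and let $e_0,\dots,e_d$ be the standard basis of $\R^{1+d}$, with
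$e_0$ the time direction. Let $\mathbb T=\bigoplus_{k=0}^N(\R^{1+d})^{\otimes k}$
be the truncated tensor algebra,
$\mathfrak g=\mathfrak g_1\oplus\dots\oplus\mathfrak g_N\subset\mathbb T$ the
free nilpotent Lie algebra and $G=\exp\mathfrak g$. The \emph{signature} of a
Lipschitz path is the element of $G$ formed by its iterated integrals. It is
invariant under reparametrization, multiplicative under concatenation and
continuous in $1$-variation \cite[Chapter 7]{FV10}. For $x\in G$ with components
$x^{(k)}$, we put $\|x\|=\max_{1\le k\le N}|x^{(k)}|^{1/k}$.

Set $\hh=\mathfrak g_2\oplus\dots\oplus\mathfrak g_N$, $D=\dim\hh$ and
$\ell(x)=\log x-x^{(1)}\in\hh$. For $a,b\in G$ and $v\in\R^{1+d}$, the map
\begin{align}\label{eq:haar}
 \hh\to\hh,\qquad u\mapsto\ell(a\exp(v+u)\,b)
\end{align}
is a bijection preserving Lebesgue measure. Indeed, by the
Baker-Campbell-Hausdorff formula it adds to each component of $u$ a polynomial in
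the lower ones.

For an $\R^d$-valued function $\psi$, we denote by $S_j(\psi;I)$ the signature over
the interval $I$ of the piecewise linear interpolation of $t\mapsto(t,\psi(t))$
on the grid $2^{-j}\Z$. If $\psi$ is Lipschitz, $S_\infty(\psi;I)$ is the
signature without interpolation. A \emph{unit interval} is an interval
$[k,k+1]$ with $k\in\Z$.

\subsection*{The fractional Brownian rough path}
The components of $B$ are independent, with $\Var(B^i(t)-B^i(s))=|t-s|^{2H}$. The
lift $\X_{s,t}\in G$ is the limit of the signatures of piecewise linear
interpolations along any sequence of equidistant grids with vanishing mesh
\cite{CQ02,FV10}. It therefore inherits self-similarity and stationarity of
increments. We use three known facts, in which $\alpha\in(\frac14,H)$ and
$y^{s,x}_t$ is the solution of \eqref{eq:RDE} started from $x$ at time $s$.
\begin{itemize}
\item[(F1)] The variable
$\|\X\|_\alpha=\sup_{0\le s<t\le1}\|\X_{s,t}\|/(t-s)^\alpha$ has all moments
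\cite[Chapter 15]{FV10}. There is $\theta=\theta(H)>0$ such that, for all
$q<\infty$ and $j\ge0$, the $L^q$-norm of
$\sup_{0\le s\le t\le1}|S_j(B;[s,t])-\X_{s,t}|$ is at most $C2^{-\theta j}$
\cite{FR14}.
\item[(F2)] If $N\ge3$ and $f\in C_b^{N+2}$, then
$|y_t^{s,x}-\mathcal E(x,\X_{s,t})|\le
C_{f,\alpha}(\|\X\|_\alpha(t-s)^\alpha)^{N+1}$ for all $x$ and $0\le s\le t\le1$,
where
\[
 \mathcal E(x,g)=x+\sum_{k=1}^N\sum_{i_1,\dots,i_k}
 (f_{i_1}\cdots f_{i_k}\mathrm{Id})(x)\,g^{i_1\dots i_k},
\]
see \cite[Chapter 10]{FV10}. This is the form that the $B$-series of \cite{RR20}
takes for a geometric driver.
\item[(F3)] Under the same assumptions, there is a random variable $\Gamma$ with
all moments such that $|y_t^{s,x}-y_t^{s,x'}|\le\Gamma|x-x'|$ for all $x,x'$ and
$0\le s\le t\le1$. It depends on $f$ only through a bound for its norm
\cite{CLL13,BFRS16}.
\end{itemize}
Where the references assume a centred driver, the time component is covered by
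applying them to $(\zeta t,B(t))$ with an independent standard normal $\zeta$, and
conditioning on $1\le\zeta\le2$.

\section{Polygons, loops and smoothing}\label{sec:loops}

In this section, we show that adding independent random loops to a path makes
the law of its signature nearly smooth in the directions of $\hh$. We first
recall the constructive form of Chow's theorem.

\begin{lemma}\label{lem:chow}
There is $P=P(d,N)$ such that, for every $x\in G$, one can compute in at most $c$
operations vectors $v_1,\dots,v_P\in\R^{1+d}$ with
$\exp(v_1)\cdots\exp(v_P)=x$ and $\sum_i|v_i|\le c\|x\|$.
\end{lemma}

\begin{proof}
Put $x_1=x$ and suppose that $\log x_k\in\bigoplus_{j\ge k}\mathfrak g_j$. Expand
its component in $\mathfrak g_k$ in a fixed basis of brackets
$[e_{i_1},[\dots,e_{i_k}]]$. For a bracket with coefficient $\lambda$, form the
corresponding iterated group commutator of the segments
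$\operatorname{sgn}(\lambda)|\lambda|^{1/k}e_{i_1},
|\lambda|^{1/k}e_{i_2},\dots,|\lambda|^{1/k}e_{i_k}$. The logarithm of its
signature is $\lambda$ times the bracket plus terms of higher level. If $s_k$ is
the product of these signatures, then $x_{k+1}=s_k^{-1}x_k$ has its logarithm in
$\bigoplus_{j>k}\mathfrak g_j$. Hence $x=s_1\cdots s_N$. The total length is
bounded on $\{\|x\|\le1\}$, and the construction commutes with dilations.
\end{proof}

For $w=(w_0,\dots,w_{\kappa-1})\in(\R^d)^\kappa$, define the loop
\[
 \psi_w(t)=t^2(1-t)^2\sum_{i<\kappa}w_it^i\quad\text{on }[0,1],
 \qquad \psi_w=0\quad\text{elsewhere}.
\]
It belongs to the Sobolev space $W^{2,2}(\R)$. We write $\psi_w^I$ for its
translate to a unit interval $I$, and put $\Phi_j(w)=S_j(\psi_w;[0,1])$ for
$j\le\infty$.

\begin{lemma}\label{lem:minor}
There are $\kappa$ and $j_*$, depending only on $d$ and $N$, and a choice of $D$
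scalar coordinates of $w$ with the following property. If $\Delta(T)$ denotes the
Jacobian determinant of $\ell\circ T$ with respect to these coordinates, then
$\inf_{j_*\le j\le\infty}\cn{\Delta(\Phi_j)}>0$.
\end{lemma}

\begin{proof}
Let $\mathfrak p_\kappa$ be the ideal of polynomials on $\hh$ that vanish at
$\ell(\Phi_\infty(w))$ for all $w\in(\R^d)^\kappa$. It is the kernel of a
homomorphism into a polynomial ring, hence prime. The ideals decrease with
$\kappa$. Chains of prime ideals in a polynomial ring have bounded length, so
$\mathfrak p_\kappa=\bigcap_{\kappa'}\mathfrak p_{\kappa'}$ for some $\kappa$.

Let $\pi$ lie in this intersection. The derivatives of the loops $\psi_w$, for all
$\kappa'$, are the polynomials of mean zero that vanish at $0$ and $1$. They are
dense among the functions of mean zero in $L^1([0,1];\R^d)$. Hence
$\pi(\ell(S_\infty(\psi;[0,1])))=0$ for every Lipschitz $\psi$ with
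$\psi(0)=\psi(1)=0$. In particular,
\[
 \pi\big(\ell(\exp(v_1)\cdots\exp(v_P))\big)=0
\]
whenever $\sum_iv_i=e_0$ and all $v_i$ have a positive time component. These
tuples form a nonempty open subset of the affine space $\{\sum_iv_i=e_0\}$, so the
identity holds on the whole space. Lemma \ref{lem:chow}, applied to
$\exp(e_0+u)$ with $u\in\hh$, gives $\pi=0$.

Thus the $D$ components of $\ell\circ\Phi_\infty$ are algebraically independent.
By the Jacobian criterion, some $D\times D$ minor of their Jacobian is a nonzero
polynomial. Finally, $\Phi_j\to\Phi_\infty$ pointwise, hence coefficientwise, as
$j\to\infty$.
\end{proof}

We fix $\kappa$, $j_*$ and $\Delta$ from now on. The \emph{weight} of a word in
the letters $0,\dots,d$ is the number of its nonzero letters. The coordinate of
$\Phi_j$ belonging to a word of weight $k$ is homogeneous of degree $k$ in $w$.

\begin{definition}
A polynomial map $T\colon(\R^d)^\kappa\to G$ is \emph{admissible} if, for some
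$j_*\le j\le\infty$, each coordinate of $T-\Phi_j$ has degree smaller than the
weight of its word. (For weight zero, this means that it vanishes.)
\end{definition}

The first level of an admissible map is constant. Since iterated integrals are
multilinear,
\begin{align}\label{eq:admissible}
 w\mapsto S_j(\phi+\psi^I_w;I)\quad\text{is admissible for every function $\phi$
 and every finite $j\ge j_*$.}
\end{align}
For $R\ge2$, we call a centred Gaussian vector in $(\R^d)^\kappa$
\emph{$R$-regular} if its covariance has all eigenvalues in $[R^{-1},R]$.

\begin{lemma}\label{lem:doeblin}
Let $T$ be admissible with $\cn T\le R$, and let $w$ be $R$-regular. Then the law
of $\ell(T(w))$ dominates $R^{-c}$ times Lebesgue measure on a ball of radius
$R^{-c}$ whose centre has norm at most $R^c$.
\end{lemma}

\begin{proof}
Weights add under concatenation of words. Hence, in a basis of $\hh$ that is
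homogeneous for the weight, a component of $\ell\circ T$ of weight $k$ equals the
same component of $\ell\circ\Phi_j$ up to terms of degree less than $k$. It
follows that the homogeneous part of top degree of $\Delta(T)$ is
$\Delta(\Phi_j)$. Apply the equivalence of norms on polynomials of bounded degree
to $\Delta(T)(\cdot/R)$. With Lemma \ref{lem:minor}, this gives a point $w^*$ with
$|w^*|\le1/R$ and $|\Delta(T)(w^*)|\ge R^{-c}$.

Let $w'$ collect the coordinates not used in $\Delta$, and put
$\tilde T(w)=(\ell(T(w)),w')$. Its Jacobian determinant is $\pm\Delta(T)$. On the
unit ball, $\tilde T$ and its first two derivatives are bounded by $R^c$. By
Cramer's rule, $|D\tilde T(w^*)^{-1}|\le R^c$. Hence there is a radius
$\varrho\in[R^{-c},1/R]$ such that $D\tilde T(w^*)^{-1}D\tilde T$ is within
$\frac12$ of the identity on the ball of radius $\varrho$ around $w^*$. By the
contraction principle, $\tilde T$ is injective on this ball, and the image
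contains a ball of radius $R^{-c}$ around $\tilde T(w^*)$. The density of $w$ is
at least $R^{-c}$ on $\{|w|\le2/R\}$. We conclude by changing variables and
integrating out $w'$.
\end{proof}

\begin{proposition}\label{prop:smoothing}
There are positive integers $c_0,c_1$ with the following property. Let $R\ge2$ be
an integer, $K=R^{c_0}$ and $1\le i\le K$. For $j\in\{1,\dots,K\}\setminus\{i\}$,
let $T_j$ be admissible with $\cn{T_j}\le R$, and put $V_j=T_j(w_j)$ with
independent $R$-regular $w_j$. Let $a,b\in G$ with $|a|,|b|\le R$, let
$\varphi\colon G\to[-1,1]$ be measurable, and set
\[
 \Psi(z)=\E\,\varphi(V_1\cdots V_{i-1}\,a\,e^z\,b\,V_{i+1}\cdots V_K),
 \qquad z\in\hh.
\]
Then, for every $M\ge1$, there is a polynomial $\pi$ of degree less than $M$ such
that
\[
 |\Psi(z)-\pi(z)|\le C\big(R^{c_1M}|z|^M+e^{-R/8}\big)
 \qquad\text{for all }z\in\hh,
\]
where $C$ depends only on $d$, $N$ and $M$.
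\end{proposition}

\begin{proof}
Fix a smooth probability density $\rho$ supported in the unit ball of $\hh$. By
Lemma \ref{lem:doeblin}, there is an integer $c'$ such that the law of $\ell(V_j)$
dominates $R^{-c'}\rho_j(u)\,du$, where
\[
 \rho_j(u)=\varrho^{-D}\rho((u-u_j)/\varrho),\qquad
 \varrho=R^{-c},\qquad|u_j|\le R^c.
\]
We may therefore generate the $V_j$ by tossing independent coins with success
probability $R^{-c'}$, and drawing $\ell(V_j)$ from $\rho_j$ in case of success and
from the remaining part of its law otherwise. Put $c_0=c'+2$.

Let $k$ be the first index with a success. Note that $|w_j|\le R$ implies
$|V_j|\le R^c$. Let $E$ be the event that $k$ exists and that $|V_j|\le R^c$ for
all $j\ne k$. Then
\[
 \PP(E^{\mathrm c})\le(1-R^{-c'})^{K-1}+\sum_j\PP(|w_j|>R)
 \le e^{-R}+cKe^{-R/4}\le ce^{-R/8}.
\]
Let $\Psi_1$ be the part of the expectation $\Psi$ that comes from $E$. We condition
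on the coins and on the $V_j$ with $j\ne k$, which determine $E$. Suppose that
$k<i$. The argument of $\varphi$ then has the form
\[
 A_1V_kA_2e^zA_3=A_1\,(V_kA_2e^zA_2^{-1})\,A_2A_3
\]
with fixed $A_1,A_2,A_3\in G$. Write $v$ for the constant first level of $V_k$. By
\eqref{eq:haar}, the conditional expectation equals
\begin{align}\label{eq:moved}
 \int_\hh\varphi\big(A_1\exp(v+u)A_2A_3\big)\,
 \rho_k\big(\ell(\exp(v+u)A_2e^{-z}A_2^{-1})\big)\,du.
\end{align}
If $k>i$, we use $A_1e^zA_2V_kA_3=A_1A_2(A_2^{-1}e^zA_2V_k)A_3$ and argue in the
same way.

In \eqref{eq:moved}, the variable $z$ occurs only in the argument of $\rho_k$. This
argument is a fixed polynomial in $(v,u,A_2,z)$. On $E$, the element $A_2$ is a
product of at most $K$ factors of norm at most $R^c$. As the algebra is
truncated, $|A_2|\le c(KR^c)^N$, which is again at most a fixed power of $R$. For
$|z|\le1$, the integrand is supported in $\{|u|\le R^c\}$, and by \eqref{eq:haar} its
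support has volume at most $c\varrho^D$. Differentiating under the integral, we
find $c_1$ such that the derivatives of $\Psi_1$ of order $l\le M$ are bounded by
$CR^{c_1l}$ on $\{|z|\le1\}$.

Let $\pi$ be the Taylor polynomial of $\Psi_1$ at $0$ of degree $M-1$. Then
$|\Psi_1(z)-\pi(z)|\le CR^{c_1M}|z|^M$. For $|z|\le1$, this is Taylor's theorem. For
$|z|>1$, both terms obey the bound separately. Since
$|\Psi-\Psi_1|\le\PP(E^{\mathrm c})$, the proof is complete.
\end{proof}

The assumption on $\cn{T_j}$ will be checked as follows. If $T$ has degree at most
$N$ and $w$ is a centred Gaussian vector with covariance at least $s^2\mathrm{Id}$,
where $0<s\le1$, then equivalence of norms gives
\begin{align}\label{eq:coeff}
 \cn T^M\le Cs^{-NM}\,\E|T(w)|^M.
\end{align}

\section{A Markovian approximation of the driver}\label{sec:markov}

\subsection{Sums of Ornstein-Uhlenbeck processes}
We will use the following Cameron-Martin inequality twice.

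\begin{lemma}\label{lem:CM}
For real-valued $\psi\in W^{2,2}(\R)$ with $\psi(0)=0$ and finitely many
$a_i\in\R$, $t_i\ge0$,
\[
 \Big|\sum_ia_i\psi(t_i)\Big|^2\le
 C\|\psi\|_{W^{2,2}}^2\Var\Big(\sum_ia_iB^1(t_i)\Big).
\]
\end{lemma}

\begin{proof}
Put $A(\xi)=\sum_ia_i(e^{\mathrm it_i\xi}-1)$. By the spectral representation of
$B^1$, the variance is a constant multiple of $\int|A(\xi)|^2|\xi|^{-1-2H}d\xi$. The
sum on the left is $\frac1{2\pi}\int\hat\psi(\xi)A(\xi)\,d\xi$. Apply the
Cauchy-Schwarz inequality and $|\xi|^{1+2H}\le1+\xi^4$.
\end{proof}

Let $Q\ge1$ be an integer and suppose first that $H\ne\frac12$. For $|i|\le Q^2$,
put $\lambda_i=e^{i/Q}$. Let $U_i$ be independent stationary $\R^d$-valued solutions
of $dU_i=-\lambda_iU_i\,dt+dW_i$, where the $W_i$ are standard Brownian motions. Set
\begin{align*}
 \chi(x)&=1-e^{-x},&\sigma_i^2&=\frac{\lambda_i^{1-2H}}{Q\,c_H},&
 \bar B(t)&=\sum_i\sigma_i(U_i(t)-U_i(0))&&\text{if }H<\tfrac12,\\
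 \chi(x)&=x-1+e^{-x},&\sigma_i^2&=\frac{\lambda_i^{3-2H}}{Q\,c_H},&
 \bar B(t)&=\sum_i\sigma_i\int_0^tU_i(s)\,ds&&\text{if }H>\tfrac12,
\end{align*}
where $c_H=\int_\R\chi(e^x)e^{-2Hx}dx$. For $H=\frac12$, we take $\bar B=W_0$ and
$\sigma_0=1$, and there are no $U_i$.

\begin{lemma}\label{lem:markov}
There are $\nu>0$ and $C_0$, depending only on $H$ and $d$, such that the following
holds. Let $\tau\ge1$ and $J\ge0$ be integers with
$\beta:=C_0\tau^32^{4J}e^{-\nu Q}\le\frac12$. Then the restrictions of $B$ and
$\bar B$ to $2^{-J}\Z\cap[0,\tau]$ have total variation distance at most $\beta$,
and every measurable function $F$ of these restrictions satisfies
\begin{align}\label{eq:transfer}
 \E|F(\bar B)|\le2\,(\E|F(B)|^2)^{1/2}.
\end{align}
\end{lemma}

\begin{proof}
We may assume that $H\ne\frac12$. Each component of $\bar B$ has stationary
increments, and its variance at time $t$ is
\[
 V(t)=\frac1{Q\,c_H}\sum_{|i|\le Q^2}\chi(\lambda_it)\lambda_i^{-2H}.
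\]
Let $\nu=\min\{2H,|1-2H|,2-2H\}$ and $h(x)=\chi(e^x)e^{-2Hx}$. For
$\operatorname{Re}z\ge0$, we have $|\chi(z)|\le2\min\{1,|z|\}$ if $H<\frac12$ and
$|\chi(z)|\le2\min\{|z|,|z|^2\}$ if $H>\frac12$. Thus the entire function $h$
satisfies $|h(x+\mathrm iy)|\le2e^{-\nu|x|}$ for $|y|\le\pi/2$. Shifting the contour
gives $|\hat h(\xi)|\le Ce^{-\pi|\xi|/2}$. By Poisson summation,
\[
 \frac1Q\sum_{i\in\Z}\chi(\lambda_it)\lambda_i^{-2H}
 =\frac{t^{2H}}Q\sum_{i\in\Z}h(\log t+i/Q)
 =t^{2H}\big(c_H+\mathcal O(e^{-\pi^2Q})\big).
\]
Moreover, $\chi(\lambda_it)\lambda_i^{-2H}\le2(1+t)^2e^{-\nu|i|/Q}$. Hence
$|V(t)-t^{2H}|\le C(1+t)^2e^{-\nu Q}$.

Let $\Sigma$ and $\bar\Sigma$ be the covariance matrices of $B$ and $\bar B$ at the
nonzero grid points. We have shown that $\bar\Sigma-\Sigma$ has Frobenius norm at
most $C\tau^32^Je^{-\nu Q}$. Next, apply Lemma \ref{lem:CM} with $t_i=i2^{-J}$ and
$\psi(t)=\sum_{i\ge1}a_i\phi(2^Jt-i)$, where $\phi$ is smooth, supported in
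$(-\frac12,\frac12)$ and $\phi(0)=1$. As
$\|\psi\|_{W^{2,2}}^2\le C2^{3J}\sum_ia_i^2$, we get
$\Sigma\ge C^{-1}2^{-3J}\mathrm{Id}$. For a suitable $C_0$, the eigenvalues
$1+\beta_i$ of $\Sigma^{-1/2}\bar\Sigma\Sigma^{-1/2}$ therefore satisfy
$\sum_i\beta_i^2\le\beta^2$. The likelihood ratio $\mathcal L$ of the two Gaussian
laws has, under the law of $B$, the second moment
\[
 \E\mathcal L^2=\prod_i(1-\beta_i^2)^{-1/2}\le(1-\beta^2)^{-1/2}\le1+\beta^2.
\]
Both claims follow from the Cauchy-Schwarz inequality.
\end{proof}

\subsection{The skeleton and its refinement}
Let $\Xi$ be the process with components $\bar B$, the $U_i$, and
\[
 I_l(t)=\int_0^t\frac{(t-s)^l}{l!}\,dW_0(s),\qquad 0\le l\le\kappa+3.
\]
The role of the $I_l$ will become clear in Lemma \ref{lem:skeleton}. The process
$\Xi$ has dimension $r\le cQ^2$ and solves a linear equation with constant
coefficients and additive noise. Thus $\Xi(t+h)=E_h\Xi(t)+\eta$, where $\eta$ is a
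centred Gaussian vector independent of the past whose law depends only on $h$. The
entries of $E_h$ and of the covariance of $\eta$ are elementary integrals of
exponential polynomials, so they can be computed in $Cr^C$ operations.

Consider a dyadic interval $[t,t+h]$ with $h=2^{-j}$. Gaussian regression of
$\Xi(t+h/2)-E_{h/2}\Xi(t)$ on $\eta$ yields, again in $Cr^C$ operations, matrices
$\mathsf A_j,\mathsf B_j,\mathsf C_j$ with the following property. Given the values
of $\Xi$ on $2^{-j}\Z$, the values at the midpoints are independent, and the one
between the values $\xi$ and $\xi'$ is distributed as
\begin{align}\label{eq:midpoint}
 \xi''=\mathsf A_j\xi+\mathsf B_j\xi'+\mathsf C_j\zeta,
 \qquad\zeta\text{ standard normal in }\R^r.
\end{align}

Fix integers $\tau\ge1$ and $0\le j_0\le J$, and put $L=2^{j_0}$. The dyadic
intervals of length $1/L$ in $[0,\tau]$ are called \emph{cells}, and the values of
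$\Xi$ at their endpoints form the \emph{skeleton}. Let $\Omega_J$ be a point and
$\Omega_j=\R^r\times\Omega_{j+1}\times\Omega_{j+1}$ for $j<J$, with standard Gaussian
measure $\gamma_j$. From endpoint values $\xi,\xi'$ and from $\omega\in\Omega_j$,
repeated use of \eqref{eq:midpoint} produces values on all points of $2^{-J}\Z$ in
an interval of length $2^{-j}$. Let $F_j(\omega;\xi,\xi')\in G$ be the signature
$S_J$ of their $\bar B$-component. It is a polynomial of degree at most $N$ in
$(\omega,\xi,\xi')$, and
\begin{align}\label{eq:recursion}
 F_j((\zeta,\omega_1,\omega_2);\xi,\xi')
 =F_{j+1}(\omega_1;\xi,\xi'')\,F_{j+1}(\omega_2;\xi'',\xi').
\end{align}

Now refine the $k$-th cell with some $\omega_k\in\Omega_{j_0}$, for each $k$. By
linearity, the $\bar B$-component of the result has the form
\begin{align}\label{eq:refined}
 \mathsf m+\sum_kZ_k(\omega_k)\qquad\text{on }2^{-J}\Z\cap[0,\tau].
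\end{align}
Here $\mathsf m$ is linear in the skeleton, while $Z_k(\omega_k)$ is linear in
$\omega_k$ and vanishes outside the interior of the $k$-th cell. If the $\omega_k$
have law $\gamma_{j_0}$ and are independent of each other and of the skeleton, then
\eqref{eq:refined} has the conditional law of $\bar B$ given the skeleton. In
particular, $\mathsf m$ is the conditional expectation of $\bar B$. It contains the
loops that we need for smoothing.

\begin{lemma}\label{lem:skeleton}
On the grid, $\mathsf m=Y+\sum_I\psi^I_{w_I}$, where the sum runs over the unit
intervals in $[0,\tau]$. The variables $Y$ and $w_I$ are functions of the skeleton
and are mutually independent. Each $w_I$ is centred Gaussian with covariance
between $(CQ)^{-1}\mathrm{Id}$ and $C\,\mathrm{Id}$.
\end{lemma}

\begin{proof}
Let $\mathcal D\psi$ be $\psi'+\psi$, $\psi'$ or $\psi''+\psi'$ according as
$H<\frac12$, $H=\frac12$ or $H>\frac12$. Since $\lambda_0=1$, the It\^o isometry and
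variation of constants give
\begin{align}\label{eq:cov}
 \E\Big[\bar B(t)\int\mathcal D\psi^I_w\cdot dW_0\Big]=\sigma_0\,\psi^I_w(t).
\end{align}
In particular, $w\mapsto\mathcal D\psi_w$ is injective. Choose a basis $(b_l)$ of
$(\R^d)^\kappa$ for which the $\mathcal D\psi_{b_l}$ are orthonormal in $L^2$. The
variables $g_{I,l}=\int\mathcal D\psi^I_{b_l}\cdot dW_0$ are independent and
standard normal. On a cell $[s,t]$, their integrands are polynomials of degree at
most $\kappa+3$, and
\[
 \int_s^t\frac{(t-u)^l}{l!}\,dW_0(u)
 =I_l(t)-\sum_{k\le l}\frac{(t-s)^{l-k}}{(l-k)!}I_k(s).
\]
Hence the $g_{I,l}$ are linear functions of the skeleton. Put
$w_I=\sigma_0\sum_lg_{I,l}b_l$. By \eqref{eq:cov},
$\E[\mathsf m\mid g]=\E[\bar B\mid g]=\sum_I\psi^I_{w_I}$ on the grid. The Gaussian
residual $Y$ is independent of $g$, and the covariance bounds follow from the
value of $\sigma_0$.
\end{proof}

\section{The sampling algorithm}\label{sec:algorithm}

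Refining one cell with Gaussian variables costs at least $2^{J-j_0}$ operations,
which is far too much. We therefore replace $\gamma_{j_0}$ by a measure with few
atoms. The tool is Carath\'eodory's theorem in the algorithmic form used in
\cite{LL12}, to which we refer as \emph{recombination}. Consider a probability
measure with $A$ atoms and $k$ test functions, one of which is the constant $1$. As
long as there are more than $k$ atoms, the vectors of test function values at
$k+1$ of them satisfy a linear relation. Moving the weights along this relation
until one of them vanishes preserves all $k$ integrals. After $\mathcal O(Ak^3)$
operations, at most $k$ atoms are left.

\begin{proposition}\label{prop:cubature}
Let $M\ge1$. There is a probability measure $\mu$ on $\Omega_{j_0}$ with at most
$Cr^C$ atoms such that
\begin{align}\label{eq:matching}
 \int\pi(F_{j_0}(\omega;\xi,\xi'))\,\mu(d\omega)
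 =\int\pi(F_{j_0}(\omega;\xi,\xi'))\,\gamma_{j_0}(d\omega)
\end{align}
for all $\xi,\xi'\in\R^r$ and all polynomials $\pi$ on $\mathbb T$ of degree at most
$NM$. Its weights, and the polynomials $F_{j_0}(\omega;\cdot,\cdot)$ belonging to
its atoms, can be computed in $C(J+1)r^C$ operations.
\end{proposition}

\begin{proof}
We first construct a probability measure $\tilde\gamma$ on $\R^r$ with at most
$Cr^{N^2M}$ atoms which has the moments of the standard normal law up to degree
$N^2M$. To do so, we take products with a one-dimensional Gauss-Hermite rule, one
coordinate at a time, and recombine with respect to the monomials of degree at
most $N^2M$ after each step.

Next, we construct measures $\mu_j$ on $\Omega_j$ which satisfy \eqref{eq:matching}
with $j$ in place of $j_0$. For $j=J$, there is nothing to do. Given $\mu_{j+1}$,
consider $\tilde\gamma\otimes\mu_{j+1}\otimes\mu_{j+1}$. The function $\pi(x_1x_2)$ has
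degree at most $NM$ in each of $x_1$ and $x_2$. By \eqref{eq:recursion}, for fixed
$\zeta$ we may thus replace both factors $\mu_{j+1}$ by $\gamma_{j+1}$ in the integral
of $\pi(F_j)$. The result is a polynomial of degree at most $N^2M$ in $\zeta$, so we
may also replace $\tilde\gamma$ by the normal law. Hence the product measure has the
required property.

We obtain $\mu_j$ by recombining it. As test functions of $\omega$, we take the
coefficients of the polynomials $\pi(F_j(\omega;\cdot,\cdot))$, where $\pi$ runs over
the monomials of degree at most $NM$. Their number is at most $Cr^{N^2M}$,
independently of $j$. The atoms $\omega$ are never stored. We only keep the
polynomials $F_j(\omega;\cdot,\cdot)$, which have at most $cr^N$ coefficients and are
obtained from \eqref{eq:recursion}. Each level therefore costs $Cr^C$ operations.
\end{proof}

We now choose the parameters. Let $\delta\in(0,1]$, put
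$\eta_0=\delta/(2c_0+4c_1+2)$, and let $M$ be the least even integer with
$\eta_0M\ge6$. Given $n\ge1$ and $\varepsilon\in(0,1]$, set
\[
 \Lambda=\max\{n/\varepsilon,\Lambda_0\},\qquad R=\lceil\Lambda^{\eta_0}\rceil,
 \qquad K=R^{c_0},\qquad\tau=nK,
\]
where $\Lambda_0=\Lambda_0(H,d,N,\delta)$ is sufficiently large. Let $j_0$, $J$ and $Q$
be, in this order, the least positive integers with
\[
 L=2^{j_0}\ge R^{2c_1+1},\qquad
 J\ge\max\{j_0,\,j_*,\,3\theta^{-1}\log_2\Lambda\},\qquad
 C_0\tau^32^{4J}e^{-\nu Q}\le\Lambda^{-2}.
\]
Then
\begin{align}\label{eq:sizes}
 KL\le C\Lambda^{\delta/2},\qquad R^{-M/2}\le\Lambda^{-3},\qquad
 J+Q\le C\log\Lambda.
\end{align}
The intervals $\mathcal I_k=[(k-1)K,kK]$, $1\le k\le n$, are called \emph{blocks}. So a
block consists of $K$ unit intervals, and a unit interval consists of $L$ cells.

\begin{definition}\label{def:algorithm}
The \emph{sampling algorithm} consists of the following steps.
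\begin{itemize}
\item[(i)] Compute the weights and polynomials of Proposition \ref{prop:cubature}.
\item[(ii)] Generate the Gaussian Markov chain $\xi_k=\Xi(k/L)$, $0\le k\le\tau L$.
\item[(iii)] For each cell, independently draw an atom $\omega_k$ of $\mu$ and
evaluate $F_{j_0}(\omega_k;\xi_{k-1},\xi_k)$.
\item[(iv)] Multiply these elements of $G$ in their natural order within each block.
\item[(v)] Apply to the $n$ products the automorphism of $G$ induced by
$e_0\mapsto\tau^{-1}e_0$ and $e_i\mapsto\tau^{-H}e_i$ for $i\ge1$. Return the results
$\hat\X_1,\dots,\hat\X_n$.
\end{itemize}
\end{definition}

\section{The error in total variation}\label{sec:tv}

We compare the signatures over the blocks in two steps. Both use Lindeberg's method
of exchanging one piece at a time. Each exchange affects one unit interval, and the
loops on the other $K-1$ unit intervals of the same block provide the smoothing.
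Throughout, $\varphi\colon G^n\to[-1,1]$ is measurable.

\begin{proposition}\label{prop:WZ}
We have
$\dtv\big((\X_{(k-1)K,kK})_{k\le n},(S_J(B;\mathcal I_k))_{k\le n}\big)
\le Cn\Lambda^{-2}$.
\end{proposition}

\begin{proof}
For deterministic vectors $w_I$, we have
$\|\sum_I\psi^I_{w_I}\|^2_{W^{2,2}}\le c\sum_I|w_I|^2$. Now let the $w_I$ be independent
centred Gaussian vectors with covariance $s^2\mathrm{Id}$. The variance of a linear
functional of $(w_I)$ is $s^2$ times the square of its maximum over the unit sphere.
By Lemma \ref{lem:CM}, there is therefore $s=s(H,d,N)\in(0,1]$ such that the
covariance of $\sum_I\psi^I_{w_I}$ is dominated by that of $B$. So we may assume that,
at all dyadic times,
\[
 B=B'+\sum_I\psi^I_{w_I}
\]
with a Gaussian family $B'$ independent of $(w_I)$. For large $\Lambda_0$, the $w_I$ are
$R$-regular.

Put $T^j_I(w)=S_j(B'+\psi^I_w;I)$, so that $T_I^j(w_I)=S_j(B;I)$. Apply
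\eqref{eq:coeff} conditionally on $B'$ and use (F1). It follows that
$\E\cn{T_I^j}^M\le C$, and that $T^j_I$ converges in $L^M$ as $j\to\infty$. By
\eqref{eq:admissible}, the limit $T^\infty_I$ is admissible. It is a function of
$B'$, and $T_I^\infty(w_I)$ is almost surely the increment of $\X$ over $I$.

We exchange $T^J_I(w_I)$ for $T^\infty_I(w_I)$, one unit interval at a time. Consider
the exchange at $I_0$, and call the other unit intervals of its block \emph{free}.
Condition on $B'$ and on all $w_I$ for which $I$ is not free. This fixes the
signatures of the other blocks, as well as
\[
 a=T^J_{I_0}(w_{I_0})\qquad\text{and}\qquad
 z=\log\big(a^{-1}T^\infty_{I_0}(w_{I_0})\big).
\]
The two signatures over $I_0$ have the same first level, so $z\in\hh$. By (F1),
$\E|z|\le C2^{-\theta J}\le C\Lambda^{-3}$. Outside an event of probability
$CKR^{-M}$, both $|a|$ and the norms $\cn\cdot$ of the maps on the free intervals are at
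most $R$. There, Proposition \ref{prop:smoothing} with $b=1$ and a constant $\pi$ gives
$|\Psi(z)-\Psi(0)|\le C(R^{c_1}|z|+e^{-R/8})$. The $nK$ exchanges thus change the
expectation of $\varphi$ by at most
\[
 CnK\big(KR^{-M}+R^{c_1}\Lambda^{-3}+e^{-R/8}\big)\le Cn\Lambda^{-2},
\]
where we used \eqref{eq:sizes} and $R^{c_1}\le L$.
\end{proof}

\begin{proposition}\label{prop:exchange}
The total variation distance between $(S_J(\bar B;\mathcal I_k))_{k\le n}$ and the result
of step {\rm(iv)} of the algorithm is at most $Cn\Lambda^{-2}$.
\end{proposition}

\begin{proof}
Call the path \eqref{eq:refined} a \emph{hybrid} if the $\omega_k$ are independent of
each other and of the skeleton, and each has a prescribed law, either
$\gamma_{j_0}$ or $\mu$. The two vectors in question are the block signatures of the two
extreme hybrids. We pass from one to the other by changing the law of one
$\omega_k$ at a time.

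\emph{Step 1: moments.} Let $x_1,\dots,x_l$ be the signatures of a hybrid over
consecutive cells within one unit interval. They are independent given the
skeleton. Since $M$ is even, $|x_1\cdots x_l|^M$ is a polynomial of degree at most $M$
in each factor. By \eqref{eq:matching}, its expectation is the same for all
hybrids. With \eqref{eq:transfer} and (F1), we get
\begin{align}\label{eq:hybrid}
 \E|x_1\cdots x_l|^M\le C.
\end{align}
In the notation of Lemma \ref{lem:skeleton}, define the admissible maps
\[
 T_I(w)=S_J\Big(Y+\sum_kZ_k(\omega_k)+\psi^I_w;\,I\Big).
\]
The map $T_I$ is independent of $w_I$, and $T_I(w_I)$ is the signature of the hybrid
over $I$. By \eqref{eq:coeff}, \eqref{eq:hybrid} and \eqref{eq:sizes},
\begin{align}\label{eq:hybridT}
 \E\cn{T_I}^M\le CQ^{NM/2}\le CR^{M/2}.
\end{align}
For large $\Lambda_0$, the $w_I$ are $R$-regular.

\emph{Step 2: one exchange.} Suppose that the $k$-th cell lies in the unit interval
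$I_0$, and again call the other unit intervals of its block free. Let $\mathcal G$ be
generated by $Y$, the $\omega_l$ with $l\ne k$, and the $w_I$ for which $I$ is not free.
The variable $\omega_k$, the free $w_I$ and $\mathcal G$ are mutually independent. The
signatures of the other blocks and the maps $T_I$ on the free intervals are
$\mathcal G$-measurable.

The space-time increment $v$ over the $k$-th cell does not depend on $\omega_k$ and is
$\mathcal G$-measurable. Write the signature over this cell as $x_k=e^z\exp(v)$ with
$z\in\hh$. The signature over $I_0$ is then $ae^zb$. Here $a$ is the product over the
preceding cells of $I_0$, and $b$ is $\exp(v)$ times the product over the subsequent
ones. Both are $\mathcal G$-measurable. Let $E\in\mathcal G$ be the event that
$|a|,|b|\le R$ and that $\cn{T_I}\le R$ for all free $I$. By \eqref{eq:transfer}, we have
$\E|\exp(v)|^M\le C$. Together with \eqref{eq:hybrid}, \eqref{eq:hybridT} and
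Markov's inequality, this gives
\[
 \PP(E^{\mathrm c})\le CKR^{-M/2}.
\]

The variable $z=\log(x_k\exp(-v))$ is a polynomial of degree at most $N$ in $x_k$. It is
a function of $\omega_k$ and of the restriction of $\mathsf m$ to the cell, and this
restriction is $\mathcal G$-measurable. As \eqref{eq:matching} holds for all endpoint
values, the conditional moments of $z$ given $\mathcal G$ up to order $M$ are the same
for both laws of $\omega_k$. In particular, $\E|z|^M$ is the same for both. For the
interpolation of $B$, scaling and (F1) show that the component of $z$ in
$\mathfrak g_l$ is $\mathcal O(L^{-lH})$ in every $L^q$. Since $l\ge2$ and $H>\frac14$,
\eqref{eq:transfer} yields
\[
 \E|z|^M\le CL^{-M/2}\le CR^{-c_1M}R^{-M/2}.
\]

On $E$, we apply Proposition \ref{prop:smoothing} conditionally on $\mathcal G$. The
polynomial $\pi$ contributes the same amount for both laws of $\omega_k$. Hence the
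exchange alters the expectation of $\varphi$ by at most
\[
 2\PP(E^{\mathrm c})+C\big(R^{c_1M}\E|z|^M+e^{-R/8}\big)\le CKR^{-M/2}.
\]

\emph{Step 3: summation.} There are $nKL$ cells, and
$nK^2LR^{-M/2}\le Cn\Lambda^{-2}$ by \eqref{eq:sizes}.
\end{proof}

\begin{theorem}\label{thm:main}
Let $H\in(\frac14,1)$, $d\ge1$, $N\ge2$ and $\delta\in(0,1]$. There is
$C=C(H,d,N,\delta)$ such that, for all $n\ge1$ and $\varepsilon\in(0,1]$, the algorithm of
Definition \ref{def:algorithm} performs at most $Cn(n/\varepsilon)^\delta$ operations and
\[
 \dtv\big((\hat\X_k)_{k\le n},(\X_{(k-1)/n,\,k/n})_{k\le n}\big)\le\varepsilon.
\]
\end{theorem}

\begin{proof}
Step (i) costs $C(J+1)r^C$ operations, and the remaining steps cost $Cr^C$ operations
per cell. By \eqref{eq:sizes} and $r\le cQ^2$, the total is at most
$Cn\Lambda^{\delta/2}(\log\Lambda)^C\le Cn\Lambda^\delta$.

By self-similarity, the automorphism in step (v) maps the law of
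$(\X_{(k-1)K,kK})_k$ to that of $(\X_{(k-1)/n,k/n})_k$. Proposition \ref{prop:WZ},
Lemma \ref{lem:markov} and Proposition \ref{prop:exchange} therefore bound the distance
by $Cn\Lambda^{-2}\le C\varepsilon/\Lambda$. This constant does not depend on
$\Lambda_0$, so it suffices to take $\Lambda_0\ge C$.
\end{proof}

\section{Global rates}\label{sec:global}

Fix an explicit Runge-Kutta method $(a_{ij},b_i)$ of classical order $p\ge3$. Such
methods exist for every $p$ \cite[Chapter II]{HNW93}. Let $N=p$ and
$f\in C_b^{p+2}$. In this section, constants may also depend on $f$, $\alpha$ and the
method, and an evaluation of $f$ counts as one operation.

For $v\in\R^{1+d}$, the simplified step of \cite{RR20} is
\[
 \Theta_v(x)=x+\sum_ib_if(Y_i)v,\qquad Y_i=x+\sum_{j<i}a_{ij}f(Y_j)v.
\]
For $g\in G$, take $v_1,\dots,v_P$ from Lemma \ref{lem:chow}. We put
$\Theta(x,g)=\Theta_{v_P}\circ\dots\circ\Theta_{v_1}(x)$ if $\|g\|\le1$, and
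$\Theta(x,g)=x$ otherwise. Our scheme is
\begin{align}\label{eq:scheme}
 \hat y_0=y_0,\qquad\hat y_k=\Theta(\hat y_{k-1},\hat\X_k),\qquad k=1,\dots,n.
\end{align}

\begin{lemma}\label{lem:local}
If $\|g\|\le1$, then $|\Theta(x,g)-\mathcal E(x,g)|\le C\|g\|^{p+1}$ for all $x\in\R^m$.
\end{lemma}

\begin{proof}
For $v\ne0$, the map $\Theta_v$ is a classical Runge-Kutta step of size $|v|$ for the
vector field $fv/|v|$. Its local error is at most $C|v|^{p+1}$ for bounded $v$. The
polygon with increments $v_1,\dots,v_P$ has length at most $c\|g\|\le c$, so the flows
along it are uniformly Lipschitz. Hence $\Theta(x,g)$ is within $C\|g\|^{p+1}$ of the
solution of the ordinary differential equation driven by the polygon. The signature
of the polygon is $g$. By Taylor's formula, this solution is within
$C\|g\|^{p+1}$ of $\mathcal E(x,g)$.
\end{proof}

\begin{theorem}\label{thm:global}
Let $\frac14<\alpha<H<1$, $p\ge3$, $q\ge1$ and $\delta\in(0,1]$. Generate $(\hat\X_k)$ as
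in Theorem \ref{thm:main}, with $\varepsilon=n^{-2q(p+1)}$ and with
$\delta/(1+2q(p+1))$ in place of $\delta$. Then the scheme \eqref{eq:scheme} costs at most
$Cn^{1+\delta}$ operations, of which at most $Cn$ are evaluations of $f$. There is a
coupling of $(\hat\X_k)$ and $B$ such that, for every $f\in C_b^{p+2}$ and every $y_0$,
\[
 \Big\|\max_{k\le n}|y(k/n)-\hat y_k|\Big\|_{L^q}\le C\,n^{1-(p+1)\alpha}.
\]
\end{theorem}

\begin{proof}
The cost follows from Theorem \ref{thm:main} and Lemma \ref{lem:chow}. Put $t_k=k/n$.
Take a maximal coupling of $(\hat\X_k)$ and $(\X_{t_{k-1},t_k})$, and then draw $B$ from
its conditional law given the latter vector. Let $E$ be the event that the two
vectors coincide and that $\|\X\|_\alpha\le n^\alpha$. By Theorem \ref{thm:main} and
(F1), $\PP(E^{\mathrm c})\le Cn^{-2q(p+1)}$.

On $E$, Lemma \ref{lem:local} and (F2) give
\[
 |\hat y_j-y_{t_j}^{t_{j-1},\hat y_{j-1}}|\le C\|\X\|_\alpha^{p+1}n^{-(p+1)\alpha}.
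\]
We telescope as in \cite[Section 4]{RR20} and use (F3):
\[
 |\hat y_k-y(t_k)|\le\sum_{j=1}^k
 \big|y_{t_k}^{t_j,\hat y_j}-y_{t_k}^{t_{j-1},\hat y_{j-1}}\big|
 \le C\,\Gamma\,\|\X\|_\alpha^{p+1}\,n^{1-(p+1)\alpha}.
\]
The random factor has all moments.

It remains to treat $E^{\mathrm c}$. Each step of the scheme has bounded length, so
$|\hat y_k-y_0|\le Cn$. By (F1) and (F2), $\sup_t|y(t)-y_0|$ has all moments. H\"older's
inequality bounds the contribution of $E^{\mathrm c}$ by
$Cn\,\PP(E^{\mathrm c})^{1/(2q)}\le Cn^{-p}$, which is smaller than the asserted bound.
\end{proof}

\begin{corollary}\label{cor:MC}
Let $H\in(\frac14,1)$, $f\in C_b^\infty$, $q\ge1$ and $\delta>0$. For $\varepsilon\in(0,1]$, one
can sample from a law within $q$-Wasserstein distance $\varepsilon$ of the law of $y(1)$
with $C\varepsilon^{-\delta}$ operations. For Lipschitz $\phi$, the expectation
$\E\phi(y(1))$ can be computed with root mean square error $\varepsilon$ using
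$C_\phi\,\varepsilon^{-2-\delta}$ operations and evaluations of $\phi$.
\end{corollary}

\begin{proof}
Choose $p$ with $(p+1)\alpha-1\ge2/\delta$. By Theorem \ref{thm:global},
$n\le C\varepsilon^{-\delta/2}$ steps suffice, at a cost of at most $Cn^2$. For the second
claim, take $q=2$ and average $\phi$ over $\mathcal O(\varepsilon^{-2})$ independent samples.
\end{proof}

\begin{remark}
\begin{itemize}
\item[(i)] For $H<\frac12$, the multilevel method of \cite{BFRS16}, which is based on
increments, has a cost bound whose exponent exceeds $2$ by an amount depending on $H$.
In Corollary \ref{cor:MC}, the exponent is arbitrarily close to $2$ for every $H>\frac14$.
\item[(ii)] Our results concern asymptotic cost in exact real arithmetic. The constants
grow quickly with $d$, $N$ and $1/\delta$. We have not studied rounding errors or
implemented the algorithm, and we make no claim about its efficiency at moderate
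accuracy.
\end{itemize}
\end{remark}

\end{document}
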